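\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{innerthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\newtheorem{innerprop}{Proposition}
\newenvironment{customprop}[1]{\renewcommand\theinnerprop{#1}\innerprop}{\endinnerprop}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{Hyperbolic Cantor set complements in 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every closed, connected, orientable smooth 4-manifold contains a Cantor set whose complement admits a complete hyperbolic metric.
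\end{abstract}

\maketitle

\section*{Introduction}

Souto and Stover \cite{SS} found a Cantor set in $\Sp^3$ with hyperbolic complement. Cremaschi and Vargas Pallete \cite{CV} showed that such complements are plentiful: they approximate, in the geometric topology, a large class of hyperbolic 3-manifolds that embed in $\Sp^3$. These results draw on the hyperbolization and Dehn filling theorems, neither of which has a counterpart in dimension four.

In dimension four the known hyperbolic complements are mostly complements of tori and Klein bottles in particular manifolds, starting with Ivan\v si\'c's five tori in $\Sp^4$, see \cite{Iv,IRT,Mar}. They have finite volume, so the ambient manifold must have positive Euler characteristic. The closest general result we know is due to Kapovich \cite{Ka}: every closed spin 4-manifold is a connected summand of a closed conformally flat manifold. Wild Cantor sets in $\Sp^4$ go back to Blankinship \cite{Bl}, but to our knowledge none was known to have hyperbolic complement. We show that a closed set of dimension zero is all that has to be removed, whatever the ambient manifold.

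\begin{customthm}{\ref{main}}
Let $X$ be a closed, connected, orientable smooth 4-manifold. There is a Cantor set $C\subset X$ such that the smooth manifold $X\setminus C$ admits a complete Riemannian metric of constant curvature $-1$.
\end{customthm}

Thus $\Sp^4$, the 4-torus, $\mathbb{CP}^2$ and the K3 surface are all end compactifications of hyperbolic manifolds. The metric can be chosen to contain an embedded ball of any given radius, so $\Hy^4$ is a geometric limit of Cantor set complements in every such $X$.

The outline of the proof comes from \cite{CV}: we enlarge a geometrically finite submanifold of $X$ again and again, until its complement falls into small pieces. In dimension three the complement is cut by surfaces attached along curves. Here it must be cut by hyperbolic 3-manifolds attached along surfaces, and these are rigid. We get around this as follows. The complement is kept in the form of a thickened 2-complex, whose edges are linked by thrice-punctured spheres and whose faces are linked by parabolic elements. A handlebody that cuts it can be replaced by a hyperbolic wall, by a variant of Mazur's trick \cite{Maz}. The wall can be bent along its thrice-punctured spheres, and fitting it in place reduces to closing polygons in the Euclidean plane. The process starts from a complex of ideal 24-cells built on a cubulation of $X$.

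Several ingredients are borrowed. The thickened 2-complexes are modelled on Turaev's shadows, as used by Costantino and Thurston \cite{CT}. The octahedral blocks are those of \cite{CFMP}, and 24-cells are assembled in a similar spirit in \cite{KM}. We use circle packings as Brooks \cite{Br} and Fuchs, Purcell and Stewart \cite{FPS} do, and pulling back a grid by an immersion follows \cite{Ka}. For bending and for combination theorems in higher dimensions see \cite{JM,BC}.

\section{Background}

\subsection{Notation and conventions}
Manifolds are smooth and corners are rounded without comment. We put $I=[-1,1]$. The quotient of the closed upper half-space model of $\Hy^4$ by a unit translation is
\[\cC=\R/\Z\times\R^2\times[0,\infty),\]
with coordinates $(x,p,t)$. Its \emph{$x$-circles} are the circles on which $(p,t)$ is constant.

A \emph{cusp region} of radius $\rho$ is the set of points of the closed upper half-space at Euclidean distance at least $\rho$ from a subspace $\R^k\subset\R^3$, $k\geq1$, divided by a discrete torsion-free group of Euclidean isometries acting cocompactly on $\R^k$. An example is $\{|p|^2+t^2\geq\rho^2\}\subset\cC$. A \emph{geometrically finite manifold} is a manifold $M$, locally modelled on $\Hy^4\cup\partial_\infty\Hy^4$, that is obtained from a compact manifold $\overline M$ by adding finitely many disjoint cusp regions. Its interior is complete and diffeomorphic to $\inte\overline M$. By \cite{Bo}, a complete finite volume hyperbolic manifold with convex boundary is a convex subset of such an $M$, onto which $M$ retracts by nearest points.

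For $k\in\{1,2,4,8\}$ let $S_k$ be the Riemann sphere punctured at the two \emph{poles} $0,\infty$ and at the $k$-th roots of unity, with its complete hyperbolic metric. The unit circle and the rays through the roots of unity triangulate $S_k$ as the suspension of a $k$-gon. For $k=4,8$ we call the roots of unity alternately \emph{even} and \emph{odd}. We call $P=S_1$ a \emph{pants}, and its three real intervals \emph{seams}. Every bijection between the cusps of two pants is induced by two isometries, one of each orientation.

On each horocycle of $S_k$ we mark four equally spaced points, the \emph{ticks}, so that every edge of the triangulation that enters the cusp passes through a tick. At the poles of $S_8$ we ask this only of the edges leading to even punctures. All isometries of $S_1$, $S_2$ and $S_4$ preserve the ticks. Note that $z\mapsto(1+z)/(1-z)$ is an isometry of $S_2$ and of $S_4$ that sends the poles to $\pm1$.

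The \emph{funnel} over $S=S_k$ is $S\times[0,\infty]$, with the metric $dr^2+\cosh^2(r)\,g_S$ and its surface at infinity.

\subsection{Some hyperbolic 3-manifolds}

Take a finite graph in $\Sp^3$, thicken its vertices to open balls and call its edges \emph{strands}. Suppose that the complement $N$ has a complete finite volume hyperbolic metric with totally geodesic boundary. Each strand gives a cusp $\R/\Z\times[0,\ell]\times\{t>2\}$, where $\R/\Z$ is the meridian. We call $\ell$ the \emph{length} of the strand. These cusps are embedded and disjoint, by Shimizu's lemma applied to the double. We write $N^-$ for their complement, and use the same notation for funnels and for $S_k$.

\begin{defin}
Such an $N$ is a \emph{block} if each boundary component is identified isometrically with some $S_k$, and the ticks at the two ends of each strand have the same $x$-coordinates. A \emph{cap} is a strand with both ends on one boundary component.

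The block is \emph{$c$-collared at $S$} if the normal exponential map identifies $(S\times[0,c])^-$ with a neighbourhood of $S^-$ in $N^-$ that misses the other boundary spheres. It is \emph{$c$-collared} if this holds at every boundary component, with disjoint neighbourhoods.
\end{defin}

Gluing two blocks along one boundary component, by an isometry preserving ticks, gives a block unless a closed strand is formed.

A triangulation of $\Sp^3$, not necessarily simplicial, gives a hyperbolic structure on the complement of its 1-skeleton \cite{CFMP}. Each tetrahedron becomes a regular ideal octahedron, with four faces glued and four on the boundary. The cusp of an edge of degree $d$ is tiled by a ring of $d$ squares, whose common sides end on edges of the vertex links. In the following cases this is therefore a block.

\begin{itemize}
\item The double of a tetrahedron gives a block $\Delta$ with four pants, any two joined by one strand.
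\item The join of an $a$-gon and a $b$-gon, with $a\in\{1,4\}$ and $b\in\{1,2,4,8\}$, gives a block $Q_{a,b}$. It has $a$ boundary components $S_b$ and $b$ boundary components $S_a$. The vertices of an 8-gon are labelled alternately even and odd. For $b>1$ the only cap of $Q_{1,b}$ joins the poles of $S_b$.
\item The \emph{Whitehead block} $Q_{1,1}$ has two pants, a cap on each, and one \emph{through strand} joining them.
\end{itemize}

The caps of $Q_{1,1}$ have degree one, so the seams at their two ends have the same $x$-coordinates. The through strand has degree four, and a side that ends on a seam of one pants ends on the unit circle of the other. Hence
\begin{equation}\label{quarter}
\text{the seams at the two ends of the through strand differ by } \tfrac14 \bmod \tfrac12 .
\end{equation}

We also need blocks with large collars. They come from circle packings.

\begin{lem}\label{packing}
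For every $\varepsilon>0$ there is a finite packing of $P$ by round discs of radius less than $\varepsilon$ such that:
\begin{enumerate}
\item the gaps are triangles and three once-punctured monogons, and the vertex of each monogon lies on a seam;
\item some set of tangency points contains exactly one vertex of each gap.
\end{enumerate}
\end{lem}

\begin{proof}
We use the Andreev--Thurston theorem \cite{Th,BS} in the following form. Give weights in $[0,\pi/2]$ to the edges of a simplicial 2-sphere with more than five vertices. If every 3-cycle of total weight at least $\pi$ bounds a face, and no 4-cycle has total weight $2\pi$, then the triangulation is realized by a pattern of round discs with these overlap angles.

Subdivide a triangle into $n^2$ triangles in the usual way. For each side add a vertex joined to all the vertices on that side, and join the three new vertices to each other. Give weight $\pi/2$ to the edges from a new vertex to its side, except for one of the two such edges at each corner. Give weight $0$ to all other edges. The hypotheses hold. The three new discs bound an ideal triangle, and its double $P$ inherits a packing. Each corner disc is centred on one seam and tangent to itself on another. This gives (1).

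The radii tend to zero as $n\to\infty$, by the length--area argument of \cite{RS}. Indeed, fix a disc $D$ and let $\lambda_j$ be the sum of the radii of the $O(j)$ discs at combinatorial distance $j$ from it. Since $P$ has area $2\pi$, the Cauchy--Schwarz inequality bounds $\sum_j\lambda_j^2/j$. So $\lambda_j=O((\log n)^{-1/2})$ for some $1\leq j\leq n/4$. This layer separates $D$ from an entire seam, because some side of the triangle is at distance at least $n/3$ from $D$. As $\lambda_j$ is small, all complementary regions of the layer but one lie in small discs or deep in the cusps. The seam lies in the remaining region, so $D$ does not, and $D$ is small.

Finally, inscribe one more disc in each triangular gap, as in \cite{FPS}. The old tangency points then satisfy (2).
\end{proof}

\begin{lem}\label{collars}
Let $c>0$.
\begin{enumerate}
\item There is a $c$-collared block with two boundary pants and three strands, each running from one pants to the other.
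\item For $S=S_4$ or $S_8$ there is a $c$-collared block whose boundary consists of $S$ and pants, with no cap on $S$.
\end{enumerate}
\end{lem}

We call the block in (1) a \emph{padding}. Inserting paddings at a pants, with the three punctures matched along their strands, lengthens the strands without changing how they are connected.

\begin{proof}
Let $S$ be $P$, $S_4$ or $S_8$. In the last two cases, colouring the punctures as poles, even and odd defines a covering $S\to P$. We choose it so that the monogon at the image of the poles has its vertex on the seam leading to the image of the even punctures. Lift the packing of Lemma \ref{packing} to $S$. Its punctured gaps are $m$-gons, with $m=1$ if $S=P$ and $m\in\{2,4\}$ otherwise.

Place the packing at infinity in the funnel over $S$. Remove the half-spaces bounded by its circles and by the circles through the vertices of each gap. These two families meet orthogonally. Double what is left along the faces of the first family. The result $E$ is the complement of a graph in $\Sp^3$ and has totally geodesic boundary. The vertices of the graph are $S$, its mirror image $S'$, and the gaps. There is a strand for each tangency point, and a strand from each punctured gap to each of $S$ and $S'$. A triangle gives a pants. A punctured $m$-gon gives a copy of $S_m$ whose poles lead to $S$ and $S'$.

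As $\varepsilon\to0$, the part of the funnel that we keep exhausts it. So $E$ is $c$-collared at $S$ for small $\varepsilon$. No other cusp can enter the collar, since its points lie on short parabolic loops, and such a loop would stay in the embedded part of the funnel.

(1) Take $S=P$. For each tangency point in Lemma \ref{packing}(2), glue the two adjacent pants by an orientation-reversing isometry that closes the strand between them to a ring. This adds a summand $\Sp^1\times\Sp^2$, and the ring crosses its sphere once. Two other strands cross that sphere, and the two possible gluings connect their ends in the two possible ways.

Choose the gluings so that there are as few other closed strands as possible. Then there are none. Otherwise, as the graph of gaps is connected, one of them would share a sphere with a different strand, and changing that gluing would merge the two. So three arcs remain. Changing the gluing at a monogon exchanges the arcs that end there on $S$ and on $S'$. The arcs and the monogons form cycles. Orienting these cycles shows how to make every arc run from $S$ to $S'$.

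Now fill each ring along a slope meeting its meridian once. This removes the new summands. By Thurston's Dehn filling theorem \cite{Th}, applied symmetrically to the double, long slopes give hyperbolic manifolds with totally geodesic boundary that converge geometrically to the unfilled one. Starting from a larger collar, we obtain one that is $c$-collared at $S$. Its double along $S'$ is $c$-collared, and the ticks match by mirror symmetry.

(2) Here $E$ is a block. The strands ending on $S$ or $S'$ respect ticks because the vertices of the punctured gaps lie on ticks of $S$. The other strands run along the mirror, which meets the boundary spheres in seams or unit circles.

Glue $Q_{1,k}$ to $S'=S_k$, poles to poles. Glue $Q_{1,m}$ to the sphere of each punctured gap, sending the ends of its cap to $\pm1$. A strand from $S$ now ends on a pants of some $Q_{1,m}$. The strands through the new caps also end on pants in both directions, so none is closed. Finally, add a padding at every pants.
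\end{proof}

\subsection{Some 4-manifold topology}

\begin{defin}
A \emph{marking} of a compact 4-manifold $Y$ is a decomposition into 0-handles, 1-handles $e\times B^3$, and products $F\times D^2$, where each \emph{face} $F$ is a compact connected planar surface. For each 1-handle, $\partial B^3$ is identified with the union of some $S_k^-$ and of discs filling its boundary circles. The solid tori $\partial F\times D^2$ are attached disjointly to the boundary of the union of the 0- and 1-handles. They meet each 1-handle fibrewise, exactly in the products of $e$ with these discs. The balls $\{s\}\times B^3$ and the discs $\{y\}\times D^2$ are the \emph{fibres}.
\end{defin}

Suppose that we choose some 1-handles, and some faces running over no other 1-handles, whose union with the 0-handles is a disjoint union of balls. We can \emph{absorb} them, by taking these balls as the 0-handles of a new marking. By handle cancellation this is possible under the following condition.
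\begin{itemize}
\item[$(*)$] Each chosen face is a disc, and runs exactly once over some 1-handle that no other chosen face meets. After deleting one such 1-handle for each face, the 0-handles and the remaining chosen 1-handles form a forest.
\end{itemize}

We now describe the only move that we perform on markings. Let $N$ be obtained by gluing blocks along pants so that the result is orientable. It is the complement of a graph, possibly with closed strands, in the boundary of a 4-dimensional handlebody $Z$ with a 0-handle for each block and a 1-handle for each gluing. Declare each boundary sphere of $N$ either \emph{attached} or \emph{free}. Let $G\subset\partial Z$ consist of the attached vertices, the closed strands, and the strands with an attached end, stopped just before any free vertex.

Suppose that $G$ is also drawn in an orientable marked manifold $Y$. This means that its attached vertices are points of the intervals $e$, with the spheres $S_k$ matched isometrically, and its strands are disjoint arcs and curves in the faces. A strand with a free end makes a \emph{slit} in its face. Assume that the union $W$ of the fibres over $G$ is two-sided, with a thin product neighbourhood $W\times I$ made of fibres, and identify $W$ fibrewise with a neighbourhood of $G$ in $\partial Z$. This prescribes a gluing of $N^-\times I$ to $\partial Y$ along $(W\cap\partial Y)\times I$.

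\begin{lem}\label{wall}
If $G\hookrightarrow Z$ is a homotopy equivalence, then this gluing extends to an embedding of $N^-\times I$ in $W\times I\subset Y$. The closure of its complement in $Y$ is the marked manifold obtained as follows:
\begin{enumerate}
\item cut $Y$ along $W$ and attach a copy of $Z$ to each of the two copies of $W$;
\item join the two copies of $Z$ by a 1-handle for each free sphere;
\item add a disc face for each strand with two free ends.
\end{enumerate}
The old faces are cut along $G$, and run over the new 1-handles at the ends of the slits.
\end{lem}

We refer to this operation as \emph{attaching the wall} $N$.

\begin{proof}
Write the double of $Z$ as $Z\cup(\partial Z\times I)\cup Z$. In it, $W\times I$ is a regular neighbourhood of $G$. Homotopic embeddings of a graph in a 4-manifold are isotopic, so $G$ is isotopic to a spine of $Z$. Hence the closure $V$ of the complement of $W\times I$ is a copy of $Z$.

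Both $V$ and $W\times I$ are orientable 4-dimensional handlebodies, and they have the same boundary. By Laudenbach--Po\'enaru \cite{LP}, every diffeomorphism of the boundary of such a handlebody extends over it. So $V\cong W\times I$ relative to the boundary, and we may replace $W\times I\subset Y$ by $V$. Now $V$ consists of $N^-\times I$, the two copies of $Z$, and the product of $I$ with a neighbourhood of the part of the graph outside $G$. This is the stated decomposition.
\end{proof}

The lemma holds for every identification of the two copies of $W$. In particular, we never need to keep track of full twists along strands.

\subsection{A combination theorem}

A \emph{port} of a geometrically finite manifold is a properly embedded totally geodesic hypersurface isometric to a part $S\times[c,\infty]$ of a funnel. We require each cusp of $S$ to enter a cusp region contained in $\cC$, with its horocycles becoming $x$-circles. There the port lies over a ray in the $p$-plane, which we start at the point over which $S\times\{0\}$ would lie. We may increase $c$ at will.

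A \emph{hub} is a geometrically finite manifold with finitely many disjoint ports, whose rays in any one cusp have distinct directions. The simplest hubs are the \emph{junctions}: take the quotient of $\Hy^4$ by the Fuchsian group of $P$, with its boundary at infinity, and take as ports the products of $P$ with finitely many rays in the normal plane. Here $\overline M=P^-\times D^2$. Any port has a neighbourhood modelled on such a Fuchsian manifold, so small rotations replace it by any number of parallel ports.

The \emph{socket} of a port is the closure of the union of the normal geodesics through $(S\times[c,\infty))^-$. Far out in a cusp it is the Euclidean $2$-neighbourhood of $\R/\Z\times\text{ray}\times\{0\}$. Elsewhere it shrinks to $S\times\{\infty\}$ as $c\to\infty$. So, given some hubs, we can fix $c$ such that their sockets are embedded and disjoint. We then fix $\rho>2$ so large that the cusp regions of radius $\rho$ meet the sockets only in these straight tubes. For junctions, $c$ and $\rho$ depend only on a lower bound for the angles between ports.

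Suppose that we are also given finitely many $c$-collared blocks $N$, whose boundary spheres are matched isometrically with distinct ports. Let $N\times[-\infty,\infty]$ be the hyperbolic 4-manifold, with its boundary at infinity, swept out by the geodesics normal to $N$. Match its two sides with those of the ports.

\begin{defin}
A \emph{layout} places the chart $\cC$ of each cusp that meets a port onto one of finitely many copies of $\cC$, by a Euclidean isometry. The images of the origins in the $p$-planes are the \emph{nodes}. We require:
\begin{enumerate}
\item the two rays at the ends of a strand of length $\ell$ point at each other from the ends of a segment of length $\ell$, and the strand matches their $x$-coordinates and their sides by the identity;
\item the discs of radius $\rho$ about the nodes are disjoint; outside these discs the $2$-neighbourhoods of the segments and of the unused rays are disjoint, and each meets only the discs at its own ends.
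\end{enumerate}
\end{defin}

The nodes and segments form a graph in each plane.

\begin{thm}\label{combination}
A layout determines a geometrically finite manifold $M'$ with the following properties.
\begin{enumerate}
\item Each hub, minus its used sockets and its cusp regions, embeds isometrically in $M'$. The unused ports are ports of $M'$.
\item To obtain $\overline{M'}$, glue the products $N^-\times I$ to the compact parts of the hubs along the ports. Then, for each plane, attach $\Sp^1\times B^3$ along the product of $\Sp^1$ with a neighbourhood of the graph in $\partial B^3=\R^2\cup\{\infty\}$.
\end{enumerate}
\end{thm}

\begin{proof}
We glue three kinds of pieces. From each hub remove the used sockets, and the cusp regions of radius $\rho$ that meet ports. From each $N^-$ remove the $c$-collars, and take the part of $N\times[-\infty,\infty]$ lying over what is left. These block pieces are compact. From each copy of $\cC$ remove the product of $\R/\Z$ with the half-balls of radius $\rho$ about the nodes and the half-tubes of radius $2$ about the segments.

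In $\cC$, the geodesics normal to a vertical hyperplane are semicircles. So the part of a block piece next to a strand is exactly such a half-tube. Next to a boundary sphere, a block piece agrees with the socket that it replaces. By condition (1) these identifications agree at the two ends of each strand. By condition (2) the half-tubes and half-balls do not interfere. Thus the frontiers of the pieces are matched in pairs, and around every point they fit together as they do in a hub or in $\cC$.

The result is locally modelled on $\Hy^4\cup\partial_\infty\Hy^4$. It is compact outside the untouched cusp regions and one cusp region of large radius for each plane. Removing sockets does not change the compact part of a hub up to diffeomorphism. A large half-ball, with a neighbourhood of a graph in its flat face removed, is a 3-ball. This gives (2).
\end{proof}

The next definition ties the geometry to the topology of $X$.

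\begin{defin}
A \emph{model} in $X$ is a hub $M$ with an identification $\overline M=X\setminus\inte Y$, where $Y\neq\varnothing$ is marked, such that:
\begin{enumerate}
\item the ports correspond to the 1-handles, each port meeting $\partial\overline M$ at infinity in a level $\{s\}\times S_k^-$;
\item each face $F$ is a disc that runs over some 1-handle, and $F\times\partial D^2$ is the frontier of a cusp region in $\cC$, fibred by its $x$-circles;
\item in each cusp, the ticks of all the ports have the same $x$-coordinates.
\end{enumerate}
It is a \emph{pants model} if all its ports are over $P$.
\end{defin}

A model gives a complete hyperbolic metric on $X\setminus Y$, well defined up to isotopy.

\begin{rem}\label{compare}
Suppose that walls are attached to a model one after another, with new walls allowed on the 1-handles created by earlier ones. Cut them into blocks along some pants, including all free pants and all pants where several walls branch, and put a junction at each. Suppose that we have a layout whose graphs in the old cusps are the graphs drawn in the old faces, with $\partial F$ collapsed to the node of $M$, and whose other graphs are trees. Then $\overline{M'}$ is the union of $\overline M$ with the thickened walls. Indeed, the pieces $\Sp^1\times B^3$ are collars: in an old cusp on $F\times\Sp^1$, and in a new one on the product of $\Sp^1$ with a disc. The new cusps correspond to the new disc faces of Lemma \ref{wall}.
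\end{rem}

\section{Reduction to the geometrically finite case}

In this section we show that $X$ contains a pants model. We first cubulate $X$ outside a ball.

\begin{lem}\label{cubes}
There are a closed set $A\subset X$ and a cubulation of a neighbourhood of $\overline{X\setminus A}$ such that:
\begin{enumerate}
\item $A$ meets the cubulation in a subcomplex containing every cube whose vertices lie in $A$, and a regular neighbourhood $H$ of $A$ is a ball;
\item every edge link is the suspension of a 4-gon or of an 8-gon;
\item the 3-cubes around the squares of degree 8 can be labelled alternately even and odd, consistently across edges.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a closed, connected, oriented surface $\Sigma\subset X$ dual to $w_2(X)$. Then $X\setminus\Sigma$ has a spin structure that does not extend over a meridian disc \cite{Ki}. Remove a small open ball $B$ meeting $\Sigma$ in a disc. What remains of $\Sigma$ has a product neighbourhood $\Sigma_0\times D^2$ in $X\setminus B$. Map it to $\R^2\times\mathbb C$ by $(y,z)\mapsto(j(y),z^2)$, where $j$ is an immersion.

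Near $\Sigma_0\times\partial D^2$ this map is an immersion, and its framing does not extend over a meridian disc. Every homotopy class of framings of $\Sigma_0$ comes from some $j$, so we can make the framing induce the given spin structure. The rest of $X\setminus B$ is obtained by attaching handles of index at most three. Since $\pi_2(SO(4))=0$, the framing extends over them. By Smale--Hirsch theory \cite{Ph}, an immersion in $\R^4$ extends over such handles whenever its framing does. We extend it slightly into $B$ as well, and pull back a fine grid $\delta\Z^4$. This gives (2). The two coordinate directions of $\mathbb C$ give the labels in (3).

Let $A$ consist of the uncubulated part of $B$ and the cubes whose vertices all lie in $B$. Let $H$ be its $\ell^\infty$-neighbourhood of radius $\delta/3$. Near $\partial B$ choose a vector field that is locally a convex combination of coordinate vectors $\pm\partial_i$ pointing strictly into $B$, using only the first two coordinates near $\Sigma$. For small $\delta$, translation along each of these vectors locally carries $A$ into $A$, and hence $H$ into $H$. So the flow carries $H$ into itself. After adding a small multiple of a field pointing strictly into $H$, it is transverse to both $\partial H$ and $\partial B$. Hence $H$ is a ball.
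\end{proof}

\begin{prop}\label{first}
There is a model in $X$ whose ports are over $S_4$ and $S_8$.
\end{prop}

\begin{proof}
Call a cube \emph{outer} if it is not contained in $A$. Then $X$ is obtained from $H$ by attaching a handle for each outer cube.

\smallskip
\textbf{Step 1: a hypersurface.} The handles of the outer 3- and 4-cubes, turned upside down, form a handlebody $Z$. The triangulation dual to the boundary of a 4-cube $\kappa$ is the join of two 4-gons. So $\partial\kappa$ contains a block $Q_{4,4}$, with a sphere for each 3-cube, a strand for each square and an octahedron for each vertex of $\kappa$. Gluing these blocks across the outer 3-cubes gives a hyperbolic manifold $N\subset\partial Z$ with totally geodesic boundary. Its closed strands are the belt circles of the handles of the outer squares.

The octahedron at a vertex $v$ of $\kappa$ has four \emph{lower} faces, one for each 3-cube of $\kappa$ at $v$, and four \emph{upper} faces, one for each edge of $\kappa$ at $v$. The lower faces make up the spheres of the blocks. The upper faces belonging to an outer edge make up a totally geodesic $S_4$ or $S_8$, triangulated as the link of the edge.

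Place $N^-\times I$ in an outer collar of $\partial Z$. Its complement is marked as follows.
\begin{itemize}
\item The 0-handles are $H$, the handles of the outer vertices and outer 4-cubes, and a small ball $B_\sigma$ at the centre of each outer square $\sigma$.
\item There is an upper 1-handle for each outer edge. There is a lower 1-handle for each outer 3-cube, and one for each boundary sphere of $N$. The latter is the product of its ball with $I$, and leads to $H$.
\item Each outer square $\sigma$ gives two annular faces starting on $B_\sigma$, an upper one in the core of its handle and a lower one in the cocore. Each strand of $N$ that is not closed gives a lower disc face.
\end{itemize}

\smallskip
\textbf{Step 2: two families of walls.} The suspension of the triangulated sphere $S_k$ is the join of a 4-gon and a $k$-gon. On each 1-handle, with sphere $S_k$, attach a wall $U=Q_{4,k}$ along one suspension vertex. Each time a face runs over a 1-handle it acquires a slit. The slits of $U$ end on distinct free spheres. If the strand of a slit has degree $d$, its sphere is an $S_d$, which it meets at a pole.

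Call two slits in a face \emph{adjacent} if their spheres are one square apart in the cusp section of $N$. For each adjacent pair attach a wall $V=Q_{4,d}$ along two consecutive vertices of its 4-gon, so that the strand between them joins the ends of the two slits. The precise gluing isometries are those of Step 3. In every case the handlebody of the wall is a ball and the graph $G$ is a tree, so Lemma \ref{wall} applies.

In a lower annulus the strands of the walls $V$ form a ring around $B_\sigma$. The same holds in an upper annulus when all the edges of $\sigma$ are outer. In all other old faces they form a path through the ends of all the slits. For upper faces this uses Lemma \ref{cubes}(1), by which at least two edges of $\sigma$ are outer and the outer edges are consecutive. So each old face is cut into rectangles and one more region.

We absorb all these regions, the halves of the old 1-handles, and the pieces of the 1-handles at the ends of the slits. To check $(*)$, first write each annular region as a 1-handle and a disc. Each wall has two 0-handles, one on each side. Those of $U$ are joined to old 0-handles by halves of old 1-handles. The boundary of a region runs once along a chain made of 0-handles of walls $V$ and of pieces of 1-handles at ends of slits. These chains are disjoint and account for all such handles. Cancel each region against a 1-handle of its chain. What remains is a forest, together with two 1-handles at each $B_\sigma$. One of these two leads to the broken lower ring, which is joined to nothing else. So $(*)$ holds.

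Let $Y$ be the resulting marked manifold. Its 1-handles correspond to the spheres that are still free: the second suspension vertex of each $U$, and the unattached spheres of each $V$. Its faces are new discs, and each runs over one of these.

\smallskip
\textbf{Step 3: the metric.} The regular ideal 24-cell has right angles and octahedral facets. We label the facets $a_1,\dots,a_4$, $b_1,\dots,b_4$, and $\Phi_T$ for $T\subset\{1,2,3,4\}$. The facet $\Phi_T$ is adjacent to $b_i$ for $i\in T$, to $a_i$ for $i\notin T$, and to $\Phi_{T'}$ when $T$ and $T'$ differ by one element. There are no other adjacencies. We write $\Phi_i$ for $\Phi_{\{i\}}$.

We treat the upper and lower sides of $N$ in the same way. For the upper side, identify an octahedron $o$ of $N$ with $\Phi_\varnothing$ so that its upper faces are the $\Phi_\varnothing\cap\Phi_i$. For the lower side use the lower faces. Call $T$ \emph{admissible} if $|T|\leq2$ and, for each $i\in T$, the face $\Phi_\varnothing\cap\Phi_i$ belongs to the sphere of a 1-handle in Step 1. For each side, each $o$ and each admissible $T$, take a 24-cell $(o,T)$. Glue these cells by reflections:
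\begin{itemize}
\item the upper and lower cells $(o,\varnothing)$ along $\Phi_\varnothing$;
\item $(o,T)$ and $(o,T\cup\{j\})$ along $b_j$, when $j\notin T$ and both exist;
\item $(o,T)$ and $(o',T)$ along $a_j$, when $j\notin T$ and $o,o'$ share $\Phi_\varnothing\cap a_j$;
\item $(o,T)$ and $(o',T)$ along $\Phi_i$, when $T\subset\{i\}$ and $o,o'$ share $\Phi_\varnothing\cap\Phi_i$.
\end{itemize}
Call the result $K$. Two adjacent glued facets of a cell form one of the pairs $(\Phi_\varnothing,a_j)$, $(\Phi_\varnothing,\Phi_i)$, $(\Phi_i,a_j)$ or $(\Phi_i,b_i)$. In each case four cells surround their common triangle. In the first three this is because $\partial N$ is totally geodesic. So $K$ is a hyperbolic manifold with convex boundary. It has finite volume, and is complete because the gluings match the symmetric horospherical sections of the cells. Let $M\supset K$ be its geometrically finite extension. Nearest point retraction identifies $\overline M$ with $K$ truncated at its ideal vertices.

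Let $\Xi\subset K$ be the union of the facets $\Phi_{T'}$ of the cells $(o,T)$, over all admissible $T'\supset T$. Those with $|T'|=0$ form $N$. Those with $|T'|=1$ form the walls $U$, with two octahedra over each triangle of the sphere. Those with $|T'|=2$ form the walls $V$, the four subsets of $T'$ giving the 4-gon. Let $\Xi^+$ be the union of the truncated $\Xi$ with the cusp sections of $K$ that meet it.

We claim that the truncated $K$ collapses to $\Xi^+$. The part of $\Xi$ in a cell $(o,T)$ is built from $\Phi_T$ by adding octahedra, each along one triangle or along two triangles with a common ideal vertex. A glued facet lies in $\Xi$ or meets it in a disc. A triangle between two glued facets lies in $\Xi$ or meets it in an edge. An ideal vertex of a glued facet lies on $\Xi$ in one of the two cells if and only if it does in the other. Hence, after truncation, each of these faces meets $\Xi^+$ in a collapsible set. A ball collapses to any collapsible polyhedron in its boundary. So we can collapse first the cells, then the glued facets and then the triangles, which proves the claim.

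By uniqueness of regular neighbourhoods, $\overline M$ is a thickening of $\Xi^+$. As in Remark \ref{compare}, the cusp sections only add collars. So $\overline M=X\setminus\inte Y$.

The free spheres are disjoint and lie in $\partial K$. As ports we take the hypersurfaces swept out from them by outward normal geodesics. For a wall $U$ we use the normal to $\Phi_\varnothing$. For a wall $V$ the sphere lies in a corner of $K$, and we use the direction bisecting the two normals. The cusp of a face of $Y$ has as its section the product of a circle with a rectangle made of one or two squares. Its rays leave diagonally from distinct corners, except for at most one, which is normal to a side. So they have distinct directions. Finally, all the blocks are glued by isometries preserving ticks, by Lemma \ref{cubes}(3). Hence the ticks agree in each of these cusps.
\end{proof}

\begin{prop}\label{pantsmodel}
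There is a pants model in $X$.
\end{prop}

\begin{proof}
Start with the model of Proposition \ref{first}. Fix $c$ and $\rho$ for it and for the junction with two opposite ports. On each 1-handle attach the block of Lemma \ref{collars}(2), along its sphere $S$ only. Since $S$ has no cap, Lemma \ref{wall} applies. Absorb the halves of the old 1-handles. The old faces have only acquired slits, so all faces are discs.

Put a junction with two opposite ports at each free pants. In the old cusps lay the strands along the rays. Give every other strand a plane of its own. With enough paddings at the free pants this is a layout, and the unused rays continue the segments. Theorem \ref{combination} and Remark \ref{compare} give a pants model.
\end{proof}

\subsection{Proof of the main theorem, assuming the geometrically finite case}

The remaining two sections prove the following.

\begin{customthm}{\ref{limit}}
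Let $g$ be the metric on $X\setminus Y$ of a pants model, and let $K\subset X\setminus Y$ be compact. There are a Cantor set $C\subset Y$ and a complete hyperbolic metric on $X\setminus C$ that agrees with $g$ on $K$.
\end{customthm}

\begin{thm}\label{main}
Let $X$ be a closed, connected, orientable smooth 4-manifold. There is a Cantor set $C\subset X$ such that the smooth manifold $X\setminus C$ admits a complete Riemannian metric of constant curvature $-1$.
\end{thm}

\begin{proof}
Apply Theorem \ref{limit} to the model of Proposition \ref{pantsmodel}.
\end{proof}

\section{Gluing argument}

This section proves the inductive step.

\begin{customprop}{\ref{gluing}}
Let $g$ be the metric on $X\setminus Y$ of a pants model. Let $K\subset X\setminus Y$ be compact, let $f\colon X\to\R$ be continuous and let $\varepsilon>0$. There is a pants model, with marked manifold $Y'\subset\inte Y$ and metric $g'$, such that $g'=g$ on $K$ and $f$ varies by less than $\varepsilon$ on each component of $Y'$.
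\end{customprop}

We use three kinds of blocks. In all of them paddings may be inserted at any pants.

A \emph{zigzag chain} is a row of Whitehead blocks, glued so that at each interior pants the through strand on either side continues into the cap on the other. It has a cap at each end and one through strand, which crosses every interior pants three times.

A \emph{tripod} is obtained from $\Delta$, with pants $P_0$ and $P_i$ for $i\in\Z/3=\{1,2,3\}$, by gluing a Whitehead block to each $P_i$. Its through strand continues the strand from $P_i$ to $P_{i-1}$, and its cap joins the other two strands at $P_i$. The strand from $P_0$ to $P_i$ then turns back, goes to $P_{i+1}$ and exits there. So each of the three outer pants has a cap and one strand to $P_0$, and there is no closed strand.

A \emph{link} is a row of three blocks $\Delta$, $Q_{1,1}$, $\Delta$. Its \emph{main strand} is the continuation of the through strand, and joins two pants that we call its ends. Every other strand leaving an end stops on a pants that is not an end. A \emph{straight chain} is a row of links glued end to end, with main strands matched.

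The strand of a chain, through or main, can be steered in its plane. To do so we cut the chain at some interior pants, its \emph{joints}, and insert junctions with two ports at angle $\pi-\theta$. At a joint of a straight chain the strand turns by $\theta$, and we take $|\theta|<\pi/2$. At a joint of a zigzag chain it turns three times by $\theta$, and we take $|\theta|<\pi/6$. The three turns are in the same direction, since a given side of the chain stays on the same side of the strand. The two segments between them are caps, whose lengths do not depend on the rest of the chain.

\begin{lem}\label{steer}
Let $\alpha\subset\R^2$ be a polygonal arc with turning angles less than $\pi/2$ in absolute value and with three non-collinear interior vertices. For $\Lambda\to\infty$, suppose that two rays are placed within bounded distance of the ends of $\Lambda\alpha$, pointing along it, with their ticks at $x\in\frac14\Z$. Then for large $\Lambda$ they can be joined by the strand of a chain of either kind, so that condition (1) of a layout holds along it and it stays within bounded distance of $\Lambda\alpha$.

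The chain may begin and end with prescribed blocks, provided that each takes up less than half of the first or last segment. The orientation of the $x$-circle at the far end is assumed to be the one transported along the strand.
\end{lem}

\begin{proof}
Put a joint at each interior vertex of $\alpha$, with a fixed number of paddings on both sides. Between the joints put runs of Whitehead blocks or of links, all glued in the same way. Starting from the first ray, condition (1) determines where each successive chart is placed.

At the far end the $x$-coordinate differs from the required one by an element of $\frac14\Z/\Z$, because blocks preserve ticks. By \eqref{quarter}, one more Whitehead block or link in a run changes this difference by a fixed odd multiple of $\frac14$. So we can make the difference zero, and also make the length of each run differ by $O(1)$ from that of its segment of $\Lambda\alpha$. Neither property depends on the angles.

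The position and direction of the far end are smooth functions of the angles. After rescaling by $1/\Lambda$, these functions are within $O(1/\Lambda)$, in the $C^1$ norm, of those for a polygonal arc with the side lengths of $\alpha$. The latter map is a submersion at the angles of $\alpha$, since infinitesimal rotations about three non-collinear points span the Lie algebra of $\mathrm{Isom}(\R^2)$. By the inverse function theorem, changing three angles by $O(1/\Lambda)$ brings the far end exactly into place.
\end{proof}

\begin{prop}\label{gluing}
Let $g$ be the metric on $X\setminus Y$ of a pants model. Let $K\subset X\setminus Y$ be compact, let $f\colon X\to\R$ be continuous and let $\varepsilon>0$. There is a pants model, with marked manifold $Y'\subset\inte Y$ and metric $g'$, such that $g'=g$ on $K$ and $f$ varies by less than $\varepsilon$ on each component of $Y'$.
\end{prop}

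\begin{proof}
The first two steps are topological. They work for chains of any lengths, with any paddings, and the graphs that they draw in the faces do not depend on these choices. The third step makes the choices.

\smallskip
\textbf{Step 1: cutting.} Push $Y$ into its interior and shrink it towards its 2-dimensional spine, until $f$ varies by less than $\varepsilon/10$ on each 0-handle and each fibre. Choose a function $h\colon Y\to\R$ with $|h-f|<\varepsilon/5$ that is constant on 0-handles and on fibres, and smooth on the intervals $e$ and on the faces. Choose regular levels, less than $\varepsilon/5$ apart throughout the range of $h$, that miss the 0-handles. Their union $W$ is two-sided. It lies over a graph $G$ made of circles and trivalent graphs, with vertices on the 1-handles.

Build a wall as follows. Attach a tripod along $P_0$ at each vertex of $G$. Along each edge join two outer pants of tripods by a zigzag chain, gluing through strands to caps. Along each circle use a zigzag chain closed up in the same way. Orient $W$, orient the tripods accordingly, and glue by orientation-reversing isometries. Then the graph of the wall is a copy of $G$ with neighbourhood $W$. It includes into the handlebody $Z$ as a homotopy equivalence, since the zigzags can be straightened by a homotopy.

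Single out one \emph{middle pants} in each chain, and regard each piece between middle pants as one block. Attach the wall by Lemma \ref{wall}, taking $W\times I$ so thin that $h$ varies by less than $\varepsilon/10$ on each of its components. Call the result $Y_1$.

The wall has no free spheres, so nothing joins the two copies of $Z$. Hence $h$ varies by less than $2\varepsilon/5$, and $f$ by less than $\varepsilon$, on each component of $Y_1$. The faces of $Y_1$ are the pieces of the old faces cut along $G$. Each of their boundary components runs over a 1-handle, because of the middle pants.

\smallskip
\textbf{Step 2: replacing the faces.} Most faces of $Y_1$ will be bounded polygons in their planes, with no room for later walls. We replace them by new ones.

On each 1-handle of $Y_1$ attach a copy of $\Delta$ along one pants. This makes a slit each time a face runs over a 1-handle. In each face $F$ of $Y_1$ choose a \emph{centre}, loops based there that form a spine of $F$, and an arc from the centre to the end of each slit, all with disjoint interiors. Together with the slits they cut $F$ into discs, each meeting $\partial F$ in one arc.

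Attach a straight chain along each of these arcs and loops, one at a time. The first is attached along one end, at a slit, and its other end is a free pants at the centre. The others are attached along both ends, using distinct points of the 1-handle at the centre. At the second end we choose the gluing isometry that matches the orientations of the meridians. Each time the handlebody is a ball and the graph is a tree, so Lemma \ref{wall} applies.

Absorb the discs into which the faces of $Y_1$ are cut, the halves of the 1-handles of $Y_1$, and the pieces of the 1-handles at the centres and at the ends of the slits. Condition $(*)$ holds as in Proposition \ref{first}. The boundary of a disc leaves a 0-handle of $Y_1$, reaches a 0-handle of a copy of $\Delta$, follows one side of some straight chains to another such 0-handle, and returns. No other disc meets the handles in the middle part. After cancelling one 1-handle there for each disc, what remains is a tree hanging from each 0-handle of $Y_1$.

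Call the result $Y'$. Its 1-handles correspond to the pants of the links that are not ends, and its faces are new discs. Since $Y'\subset Y_1$, the bound on $f$ persists.

\smallskip
\textbf{Step 3: the layout.} Replace each port of the given hub $M$ by parallel ports, one for each tripod or copy of $\Delta$ attached on its 1-handle, in the same order. The other hubs are junctions:
\begin{itemize}
\item at a middle pants, four ports at right angles, two opposite ones for the wall of Step 1 and two for the copies of $\Delta$ on its sides;
\item at a centre, equally spaced ports;
\item at a joint, two ports;
\item at a free pants, two opposite ports, one of which is unused.
\end{itemize}
The angles between ports are bounded below independently of the remaining choices. Fix $c$ and $\rho$ for all these hubs, so large that $K$ misses the sockets and the cusp regions of $M$. Put paddings next to every port, so that all blocks are $c$-collared and all strands have length at least $10\rho$.

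Let $F$ be a face of $Y$. Collapse $\partial F$ to the origin and identify $F/\partial F$ with $\R^2\cup\{\infty\}$, with $\infty$ off the graph drawn in Steps 1 and 2. By an isotopy, make this graph polygonal and arrange the following.
\begin{itemize}
\item At the origin, at the centres and at the middle pants, the arcs leave in the directions of the corresponding rays.
\item The three crossings of each middle pants are joined by two short collinear segments. These correspond to the two caps next to it.
\item Every other arc between these points satisfies the hypotheses of Lemma \ref{steer}. Here a slit and the arc continuing it count as one arc.
\end{itemize}

Dilate the drawings by a large factor $\Lambda$. Place the cusps of $M$, of the centres and of the middle pants accordingly, with their $x$-circles oriented as the circles $\{y\}\times\partial D^2$ and their ticks in $\frac14\Z$. This is possible for $M$ by condition (3) of a model.

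Paddings on the two sides of a middle pants give the two caps their required lengths up to $O(1)$. We move two of the three charts by $O(1)$, and by multiples of $\frac14$ in $x$, so that the caps fit exactly. These paddings also lengthen the two adjacent arcs, by a bounded multiple of the lengths of the caps. If the two segments were drawn short enough, this uses less than half of the adjacent segments.

Every remaining arc has its own chain, whose joints and lengths affect no other arc in these planes. So Lemma \ref{steer} applies to all of them independently, and gives condition (1) of a layout. The resulting graphs are within bounded distance of the dilated drawings, and leave the centres, the middle pants and the origin in the prescribed directions. At a joint the strand turns by less than $\pi/2$ in total, along segments of length at least $10\rho$. So condition (2) holds for large $\Lambda$.

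Each remaining strand has at least one free end, by the defining property of a link. So the graphs of the new cusps are single segments, or stars centred at a joint or a centre. Give each a plane of its own. With enough paddings at the free pants, condition (2) holds there too. The unused rays continue the segments outwards, so they have distinct directions. Their ticks agree because blocks preserve ticks.

By Theorem \ref{combination} and Remark \ref{compare} we obtain a pants model $M'$ with $\overline{M'}=X\setminus\inte Y'$. A neighbourhood of $K$ embeds isometrically in $M'$, by a map isotopic to the inclusion into $X\setminus Y'$. By isotopy extension we may take $g'=g$ on $K$.
\end{proof}

\section{Proof in the geometrically finite case}

\begin{thm}\label{limit}
Let $g$ be the metric on $X\setminus Y$ of a pants model, and let $K\subset X\setminus Y$ be compact. There are a Cantor set $C\subset Y$ and a complete hyperbolic metric on $X\setminus C$ that agrees with $g$ on $K$.
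\end{thm}

\begin{proof}
We may assume that the model is not simply connected. Indeed, otherwise its interior is $\Hy^4$ and it has no faces or 1-handles. In that case $Y$ is a ball and $X=\Sp^4$. We then use the model of Proposition \ref{pantsmodel} instead, which has cusps. It contains a half-space near its boundary at infinity, so after an isotopy its metric agrees with $g$ on $K$. Enlarge $K$ so that its interior contains a geodesic loop.

Embed $X$ in some $\R^m$, and let $f_1,f_2,\dots$ list each coordinate function infinitely often. Put $(Y_0,g_0,K_0)=(Y,g,K)$. Given $(Y_{n-1},g_{n-1},K_{n-1})$, apply Proposition \ref{gluing} with $f=f_n$ and $\varepsilon=1/n$ to get $Y_n$ and $g_n$. Then choose a compact set $K_n\subset X\setminus Y_n$ that contains $X\setminus\inte Y_{n-1}$ and the $1$-neighbourhood of $K_{n-1}$ for $g_n$. Let
\[C=\bigcap_nY_n .\]

\textbf{Claim 1:} $X\setminus C$ has a complete hyperbolic metric that agrees with $g$ on $K$.

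The sets $K_n$ exhaust $X\setminus C$, and $g_m=g_n$ on $K_n$ for $m\geq n$. So the $g_n$ define a hyperbolic metric on $X\setminus C$. A path from $K_{n-1}$ that leaves $K_n$ has length at least one, so this metric is complete.

\smallskip
\textbf{Claim 2:} $C$ is a Cantor set.

It is compact and non-empty. Each coordinate function is constant on each of its components, so it is totally disconnected. Suppose that it has an isolated point. A small punctured ball about that point is simply connected, so it lifts to the universal cover $\Hy^4$, and each lift is a neighbourhood of a different end. Since $\Hy^4$ has one end, $X\setminus C$ is simply connected. This is impossible, because it contains a geodesic loop.
\end{proof}

Since $C$ has dimension zero, duality gives $H_i(X,X\setminus C)=0$ for $i\leq3$, and $C$ does not separate any connected open set. Hence:

\begin{cor}
Every closed, connected, orientable smooth 4-manifold $X$ is the end compactification of a complete hyperbolic 4-manifold $M$. The inclusion $M\subset X$ induces isomorphisms on $H_1$ and $H_2$, and identifies the intersection forms.
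\end{cor}

Letting $K$ run through an exhaustion in Theorem \ref{limit}, we see that every pants model is a geometric limit of hyperbolic Cantor set complements in $X$. A model contains a half-space, so we also obtain:

\begin{cor}
For every such $X$ and every $R>0$, some Cantor set in $X$ has a hyperbolic complement containing an embedded ball of radius $R$. In particular, $\Hy^4$ is a geometric limit of Cantor set complements in $X$.
\end{cor}

We do not know whether Theorem \ref{main} holds for non-orientable 4-manifolds, or for $\Sp^n$ with $n\geq5$.

\end{document}
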